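\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title[The colored SYK model down to zero temperature]{The melonic approximation of the colored Sachdev-Ye-Kitaev model down to zero temperature}
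\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Sachdev-Ye-Kitaev (SYK) model with four colors of $N$ fermions each. We prove that its free energy, which is of order $N$, is given by the melonic graphs up to an error bounded by a power of $\log N$, uniformly down to zero temperature.

It follows that a window of polylogarithmic width above the ground state energy contains $e^{(S_0+o(1))N}$ eigenvalues, where $S_0>0$ is the residual entropy of the melonic equations.
\end{abstract}

\maketitle

\section{Introduction}

The role of the Sachdev-Ye-Kitaev (SYK) model \cite{SY,Kitaev} as a model of a nearly extremal black hole rests on a prediction about very low temperatures. For $N$ fermions, the sum over melonic graphs should be accurate at all inverse temperatures $1\ll\beta\ll N$ \cite{MS}. In this range the predicted entropy stays proportional to $N$ \cite{GPS,MS}, so exponentially many eigenvalues should lie just above the ground state.

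For the colored version of the model \cite{GR,Gurau,BLT}, Fusy, Lionni and Tanasa \cite{FLT} described and counted the graphs of every fixed order in $1/N$. As they point out, counting does not control the sum of the amplitudes. The difficulty grows with $\beta$, because the effective expansion parameter at low temperature is expected to be $\beta/N$.

Most non-perturbative results concern the uncolored model. The order of magnitude of the ground state energy was found in \cite{FTW,HO}, and sharp bounds for growing interaction order in \cite{BKM}. Quenched and annealed free energies were compared in \cite{ACKK}. The limiting free energy was computed for small $\beta$ in \cite{GPSZ}, and for every fixed $\beta$ by He \cite{He}, who deduced the ground state energy up to $o(N)$. To our knowledge, no better precision was known at any fixed interaction order $q\ge4$, for either version of the model. An error $o(N)$ in the energy says nothing about the entropy when $\beta$ is a power of $N$.

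Here we obtain a polylogarithmic error for the colored model with $q=4$. This establishes the melonic entropy on the whole predicted range, up to logarithmic factors.

\subsection{The colored SYK model}

\begin{definition}
Let $\psi^c_i$, for $1\le c\le4$ and $1\le i\le N$, be pairwise anticommuting Hermitian matrices of size $4^N$ whose squares are the identity. The \emph{colored SYK Hamiltonian} is
\[
H=N^{-3/2}\sum_{i,j,k,l=1}^N J_{ijkl}\,\psi^1_i\psi^2_j\psi^3_k\psi^4_l,
\]
where the $J_{ijkl}$ are independent standard Gaussian variables. We write $Z(\beta)=\Tr e^{-\beta H}$, and $E_0$ for the smallest eigenvalue of $H$.
\end{definition}

\subsection{The melonic equation}

\begin{definition}
A function $h$ on $(0,\beta)$ is \emph{reflection positive} if, for some finite positive measure $\mu$,
\[
h(t)=\int_{[0,\infty)}\frac{\cosh\lambda(t-\beta/2)}{\cosh(\lambda\beta/2)}\,d\mu(\lambda).
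\]
With $\omega_n=(2n+1)\pi/\beta$ for $n\ge0$, we then set
\begin{equation}\label{eq:sine}
\hat h_n=\int_0^\beta h(t)\sin(\omega_nt)\,dt=\int\frac{2\omega_n}{\omega_n^2+\lambda^2}\,d\mu(\lambda).
\end{equation}
\end{definition}

Sums and products of such functions are reflection positive. The recursive structure of melonic graphs leads to the Schwinger-Dyson equation
\begin{equation}\label{eq:SD}
1/\hat G_n=\omega_n/2+(\widehat{G^3})_n,\qquad n\ge0.
\end{equation}
It has a unique reflection positive solution (see \cite{He}, or Prop.~\ref{prop:melonic}). The melonic prediction for $N^{-1}\log Z(\beta)$ is
\begin{equation}\label{eq:f}
f(\beta)=2\log2+4\sum_{n\ge0}\log\Bigl(1+\frac{2(\widehat{G^3})_n}{\omega_n}\Bigr)-\frac{3\beta}2\int_0^\beta G^4 .
\end{equation}
We will see that the limits
\[
e_0=\lim_{\beta\to\infty}f(\beta)/\beta,\qquad S_0=\lim_{\beta\to\infty}\bigl(f(\beta)-\beta e_0\bigr)
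\]
exist. The second is the \emph{residual entropy}.

\subsection{Statement of the main results}

\begin{theorem}\label{thm:main}
There is a constant $A$ such that, for all large $N$,
\begin{equation}\label{eq:annealed}
0\le\log\E Z(\beta)-Nf(\beta)\le\beta(\log N)^A\qquad\text{for }1\le\beta\le N.
\end{equation}
Moreover, with probability at least $1-e^{-N}$,
\begin{equation}\label{eq:quenched}
\sup_{\beta\ge1}\frac1\beta\bigl|\log Z(\beta)-Nf(\beta)\bigr|\le(\log N)^A
\qquad\text{and}\qquad |E_0+Ne_0|\le(\log N)^A.
\end{equation}
The first inequality in \eqref{eq:annealed} holds for every $N$ and every $\beta>0$.
\end{theorem}

\begin{theorem}\label{thm:count}
We have $S_0\ge8-2\log50>0.17$. Let $W=W_N$ satisfy $W/(\log N)^A\to\infty$ and $W/N\to0$. With probability at least $1-e^{-N}$, the number of eigenvalues of $H$ in $[E_0,E_0+W]$ is
\[
e^{(S_0+o(1))N}.
\]
\end{theorem}

The proof starts in Section~\ref{sec:chords} from the usual expansion in chord diagrams (as in \cite{ES,GPSZ}). In the colored model the weight of a diagram is a fourth power, so the expansion has no sign problem, and H\"older's inequality gives the exact lower bound.

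For the upper bound, Section~\ref{sec:var} interpolates between the model and a maximization problem of value $Nf(\beta)$. Interpolation is borrowed from spin glasses \cite{GT}, and so is the use of a maximizer to obtain concentration \cite{Mourrat}. The symmetry of the maximizer and the local estimates come from reflection positivity, in the spirit of \cite{FILS,FL,JP}.

The main work is the fluctuation bound of Section~\ref{sec:fluct}. It relies on a weak quadratic interaction, added to the Hamiltonian in order to control long chords. Section~\ref{sec:proof} reduces the strength of this interaction by induction. Section~\ref{sec:entropy} proves Thm.~\ref{thm:count}.

We write $x\lesssim y$ for $x\le Cy$, where $C$ always denotes an absolute constant.

\section{Chord diagrams}\label{sec:chords}

\subsection{A positive expansion}

A \emph{chord} is an unordered pair of points of the circle $\T=\mathbb R/\beta\mathbb Z$. We identify the set $\X$ of chords with $\{(t,u):0<u<t<\beta\}$, equipped with Lebesgue measure. A function $h$ on $(0,\beta)$ is viewed as the function $h(t-u)$ on $\X$.

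Take anticommuting symbols $\psi^c_i(t)$, and define $\av{\cdot}_0$ by Wick's rule with covariance
\[
\av{\psi^c_i(t)\psi^{c'}_{i'}(u)}_0=\mathbf 1_{c=c',\,i=i'}\sgn(t-u).
\]
For distinct times this is the normalized trace of the time-ordered product. If some times coincide, it is the average over the ways of breaking the ties. The variables
\[
\bG_c(t,u)=\frac1N\sum_i\psi^c_i(t)\psi^c_i(u)
\]
commute, and $\av{\cdot}_0$ factorizes over colors. For a list $D$ of chords with distinct endpoints, $\av{\prod_{x\in D}\bG_c(x)}_0$ is the average, over labelings of the chords by $\{1,\dots,N\}$, of $(-1)$ to the number of crossings between chords of equal label. It is therefore bounded by $1$ in absolute value, and invariant under rotations and reflections of $\T$.

For $s\ge0$, a complex function $\Sigma$ and a real function $k$, both integrable on $\X$, let
\begin{align*}
\mathcal A&=\int_\X\Bigl[s\,\bG_1\bG_2\bG_3\bG_4+k(\bG_1\bG_2+\bG_3\bG_4)+\Sigma(\bG_1+\bG_3)+\overline\Sigma(\bG_2+\bG_4)\Bigr],\\
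F_s(\Sigma,k)&=\av{e^{N\mathcal A}}_0,\qquad\qquad \av{Q}=\av{Qe^{N\mathcal A}}_0/F_s(\Sigma,k).
\end{align*}
The exponential series converge absolutely. We use throughout the notation
\[
g(x)=\av{\bG_1(x)},\qquad C_2(x)=\av{\bG_1\bG_2(x)},\qquad C_4(x)=\av{\bG_1\bG_2\bG_3\bG_4(x)}.
\]
With further independent standard Gaussian variables $K_{jl},K'_{jl}$, set
\[
H_\kappa=H+\mathrm i\sqrt{\kappa/N}\sum_{j,l}\bigl(K_{jl}\psi^1_j\psi^2_l+K'_{jl}\psi^3_j\psi^4_l\bigr).
\]
Averaging over the couplings gives
\begin{equation}\label{eq:P}
P(\beta,\kappa):=\log\E\Tr e^{-\beta H_\kappa}=2N\log2+\log F_1(0,\kappa).
\end{equation}

For a symmetric function $w$ of lists of chords, write
\[
\sum\nolimits^k_Dw(D)=\sum_{n\ge0}\frac{N^n}{n!}\int_{\X^n}w(x_1,\dots,x_n)\prod_{i}k(x_i)\,dx_i .
\]
Then $\sum^{k+k'}_Dw(D)=\sum^k_D\sum^{k'}_{D'}w(D\cup D')$. Let $w_\Sigma(D)=\av{e^{N\int\Sigma\bG_1}\prod_{x\in D}\bG_1(x)}_0$. Expanding in $s$ and $k$, we obtain the basic formula
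\begin{equation}\label{eq:positive}
F_s(\Sigma,k)=\sum\nolimits^s_D\Bigl(\sum\nolimits^k_{D'}|w_\Sigma(D\cup D')|^2\Bigr)^2.
\end{equation}
For $k\ge0$, the right side increases with $s$ and $k$, and it is the fourth power of a seminorm $\tn{w_\Sigma}$.

\begin{lemma}\label{lem:compare}
For constants $s,a,b,\kappa\ge0$, a complex function $\varphi$ and a function $\gamma\ge0$,
\[
\log F_s(a\varphi,\kappa+b\gamma)-N\int_\X\bigl(3a|\varphi|^{4/3}+b\gamma^2\bigr)\le\log F_{s+a+b}(0,\kappa).
\]
\end{lemma}

\begin{proof}
Let $k=\kappa+b\gamma$. We have $w_{a\varphi}(D)=\sum^a_{D_1}w_0(D\cup D_1)\prod_{x\in D_1}\varphi(x)$. The triangle inequality, followed by H\"older's inequality in $D_1$, gives
\[
F_s(a\varphi,k)\le e^{3Na\int|\varphi|^{4/3}}F_{s+a}(0,k).
\]
Next split the inner sum of \eqref{eq:positive} according to $k=\kappa+b\gamma$. Cauchy-Schwarz in the chords weighted by $b\gamma$ gives $F_{s+a}(0,k)\le e^{Nb\int\gamma^2}F_{s+a+b}(0,\kappa)$.
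\end{proof}

Suppose that $k\ge0$. For a polynomial $Q$ in $\bG_1,\bG_3$, let $Q^*$ be obtained by conjugating the coefficients and replacing the colors $1,3$ by $2,4$. Write $w_\Sigma(Q_c;D)$ for $w_\Sigma(D)$ with a one-color polynomial $Q_c$ inserted. For $Q=Q_1Q_3$ put
\[
V_Q(D,D',D'')=F_s(\Sigma,k)^{-1/2}\,w_\Sigma(Q_1;D\cup D')\,w_\Sigma(Q_3;D\cup D''),
\]
and extend linearly. In the $L^2$ space of $\sum^s_D\sum^k_{D'}\sum^k_{D''}$ we have
\begin{equation}\label{eq:Hilbert}
\av{Q^*Q'}=(V_Q,V_{Q'}).
\end{equation}
Cauchy-Schwarz in this space gives $|g|^2\le C_2$. Cauchy-Schwarz in the variable $D$ gives $C_2^2\le C_4$.

\subsection{A priori bounds}

Let $\cF_\kappa(\beta)=\beta^{-1}\log\Tr e^{-\beta H_\kappa}$, so that $\cF_0(\infty)=-E_0$. Since the entropy lies in $[0,2N\log2]$,
\begin{equation}\label{eq:mono}
0\le\cF_\kappa(\beta')-\cF_\kappa(\beta)\le2N\log2\,(1/\beta'-1/\beta)\qquad(\beta'\le\beta\le\infty).
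\end{equation}

\begin{lemma}\label{lem:conc}
As a function of the couplings, $\cF_\kappa(\beta)$ has squared Lipschitz constant $\lesssim\kappa+1/N$. Hence, for $\beta'\le\beta$,
\begin{equation}\label{eq:conc}
0\le P(\beta,\kappa)-\beta\,\E\cF_\kappa(\beta)\lesssim\beta^2(\kappa+\tfrac1N),\qquad
P(\beta,\kappa)\le\tfrac\beta{\beta'}P(\beta',\kappa)+C\beta^2(\kappa+\tfrac1N).
\end{equation}
For $1\le\beta\le N$ and $\kappa\le4$, both $P(\beta,\kappa)$ and $\log F_4(0,4\kappa)$ are $\lesssim N\beta$.
\end{lemma}

\begin{proof}
In any state, the squared expectations of the Hermitian monomials of degree $q=2,4$ in $n$ Majorana matrices sum to $O(n^{q/2})$; see \cite{HO} and \cite[Theorem II.1]{ACKK}. This bounds the gradient of $\cF_\kappa$. Gaussian concentration and \eqref{eq:mono} then give \eqref{eq:conc}. Finally, $P(1,\kappa)\lesssim N$ by \eqref{eq:P}, and $\log F_4(0,4\kappa)\le P(2\beta,\kappa)$.
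\end{proof}

\begin{lemma}\label{lem:holder}
Let $\Sigma$ and $k$ be reflection positive, and let $M$ be a product of variables $\bG_c(x)$.
\begin{enumerate}
\item[(a)] We have $|\av M|\le1$, and $g$ is reflection positive and strictly positive.
\item[(b)] Write $s=s'+s''$ and $k=k'+k''$, with $s',s''\ge0$ and $k',k''$ reflection positive. For an arc $I$, obtain $\mathcal A_I$ from $\mathcal A$ by multiplying $s''$ and $k''$ by $2^{|x\cap I|}$ at each chord $x$. Then
\[
|\av{Me^{N\mathcal A_I}}_0|\le F_s(\Sigma,k)^{1-|I|/\beta}\,F_{s'+4s''}(\Sigma,k'+4k'')^{|I|/\beta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The exponent $N\mathcal A$ is a finite sum of terms $\int_\X h(t-u)O(t)O(u)$, with $O$ a Hermitian Majorana monomial and $h$ reflection positive. For each term, introduce $R$ auxiliary two-level systems, with frequencies $\lambda$ whose empirical law approaches the normalized measure of $h$.

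If $O$ is even, the auxiliary system is a spin with Hamiltonian $\lambda\sigma^z/2$, coupled by $(h(0^+)/R)^{1/2}O\sigma^x$. If $O$ is odd, it is a Majorana pair with Hamiltonian $\mathrm i\lambda\chi\chi'/2$, coupled by $\mathrm i(h(0^+)/R)^{1/2}O\chi$. In both cases its two-point function is $\cosh\lambda(t-\beta/2)/\cosh(\lambda\beta/2)$.

Normalize traces by the uncoupled partition function and expand in the couplings. As $R\to\infty$, the terms that use an auxiliary system more than twice vanish. The term of order $n$ is at most $K^n/\sqrt{n!}$, with $K$ independent of $R$. The thermal correlations thus converge to $\av{Me^{N\mathcal A}}_0$.

For finite $R$, the weight $\mathcal A_I$ corresponds to doubling some couplings during $I$. For unitaries $U_i$ and times $\tau_i\ge0$ of sum $\beta$, H\"older's inequality for Schatten norms gives
\[
\Bigl|\Tr\prod_ie^{-\tau_iH_i}U_i\Bigr|\le\prod_i(\Tr e^{-\beta H_i})^{\tau_i/\beta}.
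\]
This proves (b) and the bound in (a). The spectral decomposition shows that $g$ is reflection positive, a property preserved by bounded pointwise limits. Since $g(0^+)=1$, it is positive.
\end{proof}

\subsection{The equation of motion}

Extend $\bG_c$, $g$, $\Sigma$ and $\sgn$ to antisymmetric antiperiodic kernels, and $k$ to a symmetric periodic kernel. Let $*$ denote composition of kernels over one period. For reflection positive $\Sigma$ and $k$, set
\[
\bS=s\,\bG_2\bG_3\bG_4+k\,\bG_2+\Sigma .
\]
Given a reflection positive function $\Sigma_0$, let $r$ be the function $g$ associated with $F_0(\Sigma_0,0)$. Thus $r=\sgn$ when $\Sigma_0=0$.

\begin{lemma}\label{lem:eom}
We have $r=\sgn+\sgn*\Sigma_0*r$. With $\bR=(\bS-\Sigma_0)*\bG_1$, every monomial $M$ satisfies
\begin{equation}\label{eq:eom}
\av{\bG_1(t,u)M}=\av{(r+r*\bR)(t,u)M}+\frac1N\sum\bigl\langle[r(t,u')\bG_1(u,t')-r(t,t')\bG_1(u,u')]M'\bigr\rangle .
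\end{equation}
The sum runs over the factors $\bG_1(t',u')$ of $M$, and $M'$ is $M$ without that factor.
\end{lemma}

\begin{proof}
For $\Sigma_0=0$, contract $\psi^1_i(t)$ by Wick's rule with $\psi^1_i(u)$, with the exponent, or with $M$. Applied to $F_0(\Sigma_0,0)$ and $M=1$, this gives the equation for $r$. The general case follows by applying the operator $1+r*\Sigma_0*{}$ in the variable $t$.
\end{proof}

We call the terms of the last sum \emph{contractions}.

\section{A variational interpolation}\label{sec:var}

For $0\le s<1$, put $b=s(1-s)/2$ and $a=1-s-b$. Define
\begin{equation}\label{eq:Y}
Y(s,\kappa)=\sup_{\varphi,\gamma}\Bigl[\log F_s(a\varphi,\kappa+b\gamma)-N\int_\X\bigl(3a|\varphi|^{4/3}+b\gamma^2\bigr)\Bigr],
\end{equation}
over complex $\varphi\in L^{4/3}(\X)$ and real $\gamma\in L^2(\X)$. When $s=0$, the variable $\gamma$ is omitted. Taking $\varphi=\gamma=0$ shows that $Y\ge0$.

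\subsection{Symmetry of a maximizer}

\begin{lemma}\label{lem:complete}
Let $p\in\{2,4\}$ and $p'=p/(p-1)$. For every square matrix $B$ there are matrices $B_\pm$, real if $B$ is, such that, in entrywise norms,
\[
\begin{pmatrix}B_-&B\\B^\dagger&B_+\end{pmatrix}\succeq0,\qquad\|B_-\|_{p'}^{p'}+\|B_+\|_{p'}^{p'}\le2\|B\|_{p'}^{p'}.
\]
\end{lemma}

\begin{proof}
Otherwise, convex separation gives a positive semidefinite matrix $M$, with blocks $M_-,M_0,M_+$, whose pairing with every Hermitian block matrix of this form obeying the norm bound is negative. The matrix $(|M_{ij}|^p)$ is positive semidefinite by the Schur product theorem. Testing it on $(1,\dots,1,-1,\dots,-1)$ gives $\|M_-\|_p^p+\|M_+\|_p^p\ge2\|M_0\|_p^p$. By duality, the diagonal blocks can therefore contribute at least $2\|B\|_{p'}\|M_0\|_p$ to the pairing. The off-diagonal blocks contribute at least the negative of this number, a contradiction. For real $B$, take real parts.
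\end{proof}

\begin{prop}\label{prop:max}
The supremum \eqref{eq:Y} is attained at a pair of reflection positive functions of $t-u$. They satisfy $\varphi=g^3$ and $\gamma=C_2$.
\end{prop}

\begin{proof}
The bound $\log F_s\le N\int(s+2|k|+4|\Sigma|)$ gives coercivity. Each term in the series for $F_s$ is a multilinear form with bounded kernel, so $F_s$ is weakly continuous on bounded sets. The maximizers thus form a nonempty weakly compact set. They satisfy the Euler-Lagrange equations $\varphi=\bar g|g|^2$ and $\gamma=C_2$, and are therefore bounded and continuous. Choose a maximizer with the largest value of
\[
\Theta=\re\int_\X(\varphi+\gamma)(t,u)\int_{-1}^1e^{\lambda(t-u-\beta/2)}\,d\lambda\,dt\,du .
\]
This functional is invariant under rotations and reflections.

Fix a reflection $\vartheta$ of $\T$. After a rotation, $\vartheta t=\beta-t$. Let $I=(0,\beta/2)$ and $B(t,t')=\varphi(\vartheta t,t')$ for $t,t'\in I$. Given kernels $B_\pm$ as in Lemma~\ref{lem:complete}, define $\varphi^+$ to be $\varphi$ on chords inside $I$, $\overline{\varphi\circ\vartheta}$ on chords inside $\vartheta I$, and $B_+$ on chords joining the two halves. Define $\varphi^-$ in the same way from $\vartheta I$ and $B_-$, and construct $\gamma^\pm$ likewise. We claim that the kernels can be chosen so that the corresponding values of $F_s$ satisfy
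\begin{equation}\label{eq:RP}
F^2\le F^+F^-.
\end{equation}

Suppose first that the kernels joining the halves are constant on the squares of a regular grid. Lemma~\ref{lem:complete} then gives vectors with $B(t,t')=(e_-(t),e_+(t'))$ and $B_\pm(t,t')=(e_\pm(t),e_\pm(t'))$. The conjugate vectors serve for the colors $2,4$, and the constants $s,\kappa$ factorize trivially. Expand $F$ in the chords joining the halves, and use
\[
\prod_{j=1}^n\psi_{i_j}(\vartheta t_j)\psi_{i_j}(t'_j)=\psi_{i_n}(\vartheta t_n)\cdots\psi_{i_1}(\vartheta t_1)\,\psi_{i_1}(t'_1)\cdots\psi_{i_n}(t'_n).
\]
This writes $F=\sum_\alpha\Tr[(O^-_\alpha)^\dagger O^+_\alpha]$, where each time-ordered operator $O^\pm_\alpha$ is built from one half, and $F^\pm=\sum_\alpha\Tr[(O^\pm_\alpha)^\dagger O^\pm_\alpha]$. So \eqref{eq:RP} is Cauchy-Schwarz. In general, average the kernels over finer and finer grids and take weak limits of $B_\pm$.

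By \eqref{eq:RP} and the norm bound of Lemma~\ref{lem:complete}, both pairs $(\varphi^\pm,\gamma^\pm)$ are maximizers. With $e_\lambda(t)=e^{\lambda(t-\beta/4)}$, the quantity $\Theta^++\Theta^--2\Theta\le0$ is the sum of
\[
\int_{-1}^1\bigl(e_\lambda,(B_-+B_+-B-B^\dagger)e_\lambda\bigr)\,d\lambda
\]
and the analogous term for $\gamma$. Both terms are nonnegative, so both vanish. The $e_\lambda$ span a dense subspace of $C(\bar I)$. Hence every vector $(e,-e)$ is null for the block kernel, and $B=B_-$ is Hermitian and positive semidefinite.

In particular, $\varphi(\vartheta x)=\overline{\varphi(x)}$ whenever $x$ crosses the axis of $\vartheta$. Taking for the axis the bisector of $x$, and then nearby lines, shows that $\varphi$ is real and invariant under rotations. By Widder's theorem \cite{Widder}, a continuous function for which $\varphi(t+t')$ is a positive semidefinite kernel is the two-sided Laplace transform of a positive measure. Since $\varphi$ is bounded and $\varphi(t)=\varphi(\beta-t)$, it is reflection positive. The same argument applies to $\gamma$.
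\end{proof}

\subsection{The melonic endpoint}

\begin{prop}\label{prop:melonic}
Equation \eqref{eq:SD} has a unique reflection positive solution, and
\[
2N\log2+Y(0,0)=Nf(\beta),\qquad 4f(\beta/4)\le f(\beta)+6\log2 .
\]
For $N$ large, $1\le\beta\le N$ and $\kappa\beta\le1$, we have $Y(0,\kappa)\le Y(0,0)+C\kappa N\beta\log N$.
\end{prop}

\begin{proof}
Prop.~\ref{prop:max} and Lemma~\ref{lem:eom} provide a solution. Let $G$ be any reflection positive solution. For $t\le\beta/2$, choose $n$ with $1\le\omega_nt\le5$. By \eqref{eq:sine}, $th(t)\lesssim\hat h_n$ for every reflection positive $h$. Since $\hat G_n(\widehat{G^3})_n\le1$, we get $G(t)^4\lesssim t^{-2}$. Also $G\le1$, because $\omega_n\hat G_n\le2$. Therefore $\int_\X G^2\lesssim\beta\log(2\beta)$ for $\beta\ge1$.

For reflection positive $\Sigma$, the model $F_0(\Sigma,\kappa)$ is quadratic once $K,K'$ are fixed. With $\lambda_i$ the eigenvalues of $KK^T/N$, the Gaussian integral is
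\[
F_0(\Sigma,\kappa)=\Bigl(\E\prod_{i=1}^N\prod_{n\ge0}\frac{(\omega_n/2+\hat\Sigma_n)^2+\kappa\lambda_i}{(\omega_n/2)^2}\Bigr)^2 .
\]
For $x>0$ and $y\ge0$ we have $\log(x^2+y)\le2(x-1)+e^2y$, as one sees by treating $x\ge1/e$ and $x\le1/e$ separately. Apply this with $x=\hat G_n(\omega_n/2+\hat\Sigma_n)$ and $y=\kappa\lambda_i\hat G_n^2$. Parseval's identity $\sum_n\hat h_n\hat h'_n=\int_\X hh'$ yields
\[
\log F_0(\Sigma,\kappa)\le\log F_0(G^3,0)+4N\int_\X G(\Sigma-G^3)+2\log\E\exp\Bigl(\frac{e^2\kappa}N\sum_{j,l}K_{jl}^2\int_\X G^2\Bigr).
\]
The last term vanishes for $\kappa=0$, and is $\lesssim\kappa N\beta\log N$ in the stated range. Moreover $4G\Sigma-3\Sigma^{4/3}\le G^4$, with equality only for $\Sigma=G^3$. By Prop.~\ref{prop:max}, this gives the value of $Y(0,0)$ and the bound on $Y(0,\kappa)$. It also shows that $G^3$ is the only reflection positive maximizer for $\kappa=0$, so $G$ is unique.

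Finally, place a maximizer for $\beta/4$ on each of four disjoint arcs, and let $\varphi$ vanish on all other chords. Then $F_0$ factorizes, so $f(\beta)-2\log2\ge4(f(\beta/4)-2\log2)$.
\end{proof}

\subsection{The derivative of the interpolation}

\begin{prop}\label{prop:deriv}
The function $s\mapsto Y(s,\kappa)$ is Lipschitz. For almost every $s$, at the maximizer of Prop.~\ref{prop:max},
\[
0\le\partial_sY\le N\beta\int_0^\beta(C_4-g^4).
\]
Moreover, $Y(0,0)\le Y(s,\kappa)\le\log F_1(0,\kappa)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:holder}, the supremum may be restricted to $0\le\varphi,\gamma\le1$. So $e^Y\ge1$ is the supremum of a uniformly Lipschitz family. At a point of differentiability we may differentiate with the maximizer held fixed. Since $a'+b'=-1$,
\[
\partial_sY=N\int_\X\bigl[(C_4-g^4)+b'(C_2^2-g^4)\bigr].
\]
Now use $|b'|\le1/2$ and $g^4\le C_2^2\le C_4$. The last assertion follows from monotonicity in $s$ and $\kappa$, and from Lemma~\ref{lem:compare}.
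\end{proof}

With Prop.~\ref{prop:melonic}, this already proves $\log\E Z(\beta)\ge Nf(\beta)$ for all $N$ and $\beta$.

\section{Fluctuations at a maximizer}\label{sec:fluct}

From now on $N$ is large, and $\Lambda=\lceil(\log N)^2\rceil$.

\begin{prop}\label{prop:fluct}
There is a constant $A_0$ such that the following holds with $L=\Lambda^{A_0}$. Suppose that $\beta\ge1$, that $L/N\le\kappa\le1/\beta$, and that
\begin{equation}\label{eq:hyp}
P(\beta,4\kappa)\le Nf(\beta)+\Lambda\kappa N\beta .
\end{equation}
Then for $0<s\le1-L/N$, the maximizer of Prop.~\ref{prop:max} satisfies
\[
\int_0^\beta(C_4-g^4)\le\frac L{N(1-s)}+\kappa .
\]
\end{prop}

Throughout the proof, $\av{\cdot}$ refers to this maximizer, so that $\Sigma=ag^3$ and $k=\kappa+bC_2$. We set $F=F_s(\Sigma,k)\ge e^{Y}\ge1$ and
\[
\theta=L^{-1/10},\qquad\sigma^2=\frac1{N(1-s)},\qquad\eta=\frac1{\theta N}.
\]
Thus $N^{-1/2}\le\sigma\le\theta^5$, $\kappa N\ge\theta^{-10}$ and $\eta\le\kappa$.

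We write $x\prec y$ for $x\le\Lambda^Cy$, where $C$ \emph{does not depend on $A_0$}. We take $A_0$ so large that $\sqrt\theta\,\Lambda^C\to0$ for each of the finitely many exponents $C$ that occur.

\subsection{Marked chords}

Let $\delta_c=\bG_c-g$ and $\bM=\delta_1\delta_2+\delta_3\delta_4+\eta$. For a list $\by=(y_1,\dots,y_m)$ of \emph{marked chords}, define
\[
\Psi=\Bigl\langle\prod_j\bM(y_j)\Bigr\rangle,\qquad\av Q_\by=\frac1\Psi\Bigl\langle Q\prod_j\bM(y_j)\Bigr\rangle,\qquad\|Q\|_\by^2=\av{Q^*Q}_\by .
\]
All lists will have length $m\le2\Lambda^3$. We can expand $\prod_j\bM(y_j)=\sum_XX^*X$, where $X$ runs over the $3^m$ products whose $j$th factor is $\delta_1(y_j)$, $\delta_3(y_j)$ or $\sqrt\eta$. By \eqref{eq:Hilbert}, $\|\cdot\|_\by$ is a Hilbert seminorm and $\Psi\ge\eta^m$. Set
\[
\rho_\by(x)=\av{\bM(x)}_\by=2\|\delta_1(x)\|_\by^2+\eta,\qquad\eps_m^2=\sup_{|\by|\le m}\sup_x\rho_\by(x).
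\]
Lemma~\ref{lem:holder} gives the crude bound
\begin{equation}\label{eq:crude}
\eps_m^2\le9(9/\eta)^m .
\end{equation}

Write $(\by,x)$ for the list $\by$ with $x$ appended. By definition,
\begin{equation}\label{eq:append}
\|\delta_c(x)Q\|_\by\le\rho_\by(x)^{1/2}\|Q\|_{\by,x}\qquad(c=1,3).
\end{equation}
Cauchy-Schwarz between odd and even colors therefore gives, for arbitrary colors,
\begin{equation}\label{eq:product}
|\av{\delta_{c_1}(x_1)\cdots\delta_{c_n}(x_n)}_\by|\le\eps_{m+n-1}^{\,n}.
\end{equation}
In this bound, one factor of odd color and one of even color may each be counted as $\rho_\by(x_i)^{1/2}$ instead of $\eps_{m+n-1}$.

\subsection{Preliminary estimates}

\begin{lemma}\label{lem:strip}
For every list $\by$ and every arc $I$,
\begin{align}
\int_{I\times\T}\rho_\by&\prec|I|+\frac1{\kappa N},\label{eq:strip1}\\
\int_{I\times\T}\av{s\,\bG_1\bG_2\bG_3\bG_4+k\,\bG_1\bG_2}_\by&\prec|I|+\frac1N.\label{eq:strip2}
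\end{align}
Moreover, $\int_0^\beta(g^2+C_2+k+\Sigma)\prec1$.
\end{lemma}

\begin{proof}
The function $\sum_X|V_X|^2/\Psi$ is a probability density on triples $(D,D',D'')$. Tag each chord $x$ of $D'$ and $D''$ independently with probability $\kappa/k(x)$. Let $n_I$ be the number of endpoints of tagged chords in $I$. Its mean is
\[
\kappa N\int_{I\times\T}\av{\bG_1\bG_2+\bG_3\bG_4}_\by .
\]
By Lemma~\ref{lem:holder}(b), the mean of $2^{n_I}$ is at most $(9/\eta)^m(F'/F)^{|I|/\beta}$, where $F'=F_s(\Sigma,k+3\kappa)$. By Prop.~\ref{prop:deriv} and \eqref{eq:hyp},
\[
\log(F'/F)\le Y(s,4\kappa)-Y(s,\kappa)\le\Lambda\kappa N\beta .
\]
Jensen's inequality shows that the mean of $n_I$ is $\prec1+\kappa N|I|$. For the empty list and $|I|=1$, this gives $\int_0^\beta C_2\prec1$, and hence the last assertion. Then \eqref{eq:strip1} follows from $\|\delta_c\|_\by^2\le2\|\bG_c\|_\by^2+2g^2$ and $\eta\beta\le1$.

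For \eqref{eq:strip2}, tag all chords of $D$, $D'$ and $D''$. Now $F'=F_{4s}(\Sigma,4k)$, and Lemmas~\ref{lem:compare} and~\ref{lem:conc} give
\[
\log F'\le\log F_4(0,4\kappa)+N\int_\X(3ag^4+4bC_2^2)\prec N\beta .
\]
Jensen's inequality applies as before.
\end{proof}

The next lemma uses that the maximum in \eqref{eq:Y} is taken over all complex functions. For a test function $\zeta$, write
\[
\delta_c(\zeta)=\int\zeta\,\delta_c,\qquad[\zeta]=\min\bigl(\sigma\|\zeta/g\|_2,\ \sigma^{1/2}\|\zeta\|_{4/3}\bigr).
\]

\begin{lemma}\label{lem:linear}
For bounded real $\zeta$ on $(0,\beta)^2$ and $c=1,3$,
\[
\|\delta_c(\zeta)\|_\by^2\prec\nu^2+[\zeta]^2,\qquad\text{where }\nu^2=\frac1N\int\frac{\zeta^2}k .
\]
\end{lemma}

\begin{proof}
By symmetry we may take $c=1$ and $\zeta\neq0$ supported on $\X$.

\emph{Moments without marked chords.} The function $h(z)=|1+z|^{4/3}-1-\frac43\re z$ is convex, and $h(z)\lesssim\min(|z|^2,|z|^{4/3})$. For complex $\xi$, maximality gives
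\[
\log\frac{\tn{w_\Sigma(e^{\delta_1(\xi)};\cdot)}^4}F=\log\frac{F_s(\Sigma+\xi/N,k)}F-4\re\int g\xi\le3Na\int g^4\,h\Bigl(\frac\xi{Nag^3}\Bigr).
\]
The right side is $\lesssim1$ if $[\xi]\le1$. By convexity, the same holds for $\xi=\sum z_j\xi_j$ with $\sum|z_j|[\xi_j]\le1$. Apply Cauchy's estimate in the $z_j$, together with $\|V_{Q_1Q_3}\|\le F^{-1/2}\tn{w_\Sigma(Q_1;\cdot)}\,\tn{w_\Sigma(Q_3;\cdot)}$. For colors $c_j\in\{1,3\}$ we obtain
\begin{equation}\label{eq:cauchy}
\|V_{\delta_{c_1}(\xi_1)\cdots\delta_{c_n}(\xi_n)}\|\lesssim n^n\prod_j[\xi_j].
\end{equation}

\emph{Smearing the marked chords.} Let $\tau=e^{-\Lambda^4}$, and place the origin in the middle of a largest gap between endpoints of $\by$. In each product $X$, order the endpoints, breaking ties uniformly at random, and move the $j$th one forward by a uniform amount in $[j\tau,(j+1)\tau]$. Call the averaged product $X_\tau$.

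These moves preserve the order. By \eqref{eq:eom} with $r=\sgn$ and Lemma~\ref{lem:holder}(a), the expectation of a monomial is $C\beta$-Lipschitz in each endpoint as long as the order within its color is unchanged. The chords $x$ having an endpoint within $(2m+1)\tau$ of an endpoint of $\by$ have measure $\lesssim m^2\beta\tau$. Hence
\[
\|V_{X-X_\tau}\|^2+\int_\X\|V_{\delta_1(x)(X-X_\tau)}\|^2dx\le C^mN^3\tau .
\]
Let $\Omega=\Psi^{-1/2}\bigoplus_XV_{X_\tau}$, and let $\mathsf a$ be the operator $V_Q\mapsto\nu^{-1}V_{\delta_1(\zeta)Q}$. Since $\Psi\ge N^{-m}$ and $m\log N=o(\Lambda^4)$, Cauchy-Schwarz in $x$ gives
\[
\|\Omega\|=1+o(1),\qquad\|\mathsf a\Omega\|=\nu^{-1}\|\delta_1(\zeta)\|_\by+o(1).
\]
Each smeared chord is a test function with $[\xi]\le\tau^{-1/2}$. For $n=\Lambda^8$, \eqref{eq:cauchy} therefore gives $\|\mathsf a^n\Omega\|^{1/n}\prec[\zeta]/\nu$.

\emph{From a high moment to the first.} The $L^2$ space of $\sum^k_{D'}$ is a bosonic Fock space. On it, the map $w\mapsto\int\zeta(x)\,w(\,\cdot\,\cup x)\,dx$ is an annihilation operator whose commutator with its adjoint is $\nu^2$. The operator $\nu\mathsf a$ differs from it by a constant. So $\mathsf n=\mathsf a^\dagger\mathsf a$ has spectrum $\{0,1,2,\dots\}$, and
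\[
(\mathsf a^\dagger)^n\mathsf a^n=\mathsf n(\mathsf n-1)\cdots(\mathsf n-n+1)\ge(\mathsf n-n)_+^n .
\]
Jensen's inequality gives $\|\mathsf a\Omega\|^2\lesssim n+\|\mathsf a^n\Omega\|^{2/n}\prec1+[\zeta]^2/\nu^2$.
\end{proof}

We now prepare a recursion for $\eps_m$. For $\ell\le\beta/4$, let $p$ be the kernel that averages over $[-\ell,\ell]$. For $\ell>\beta/4$, let $p=0$. Put $U=\delta_1-p*\delta_1$ and
\[
\Xi=\sup\bigl\{|\av{\delta_2(x)U(t,u)}_\by|:\ |\by|\le m,\ x\in\X,\ t,u\in\mathbb R\bigr\}.
\]
Since $U$ is a combination of values of $\delta_1$ of total mass at most $2$, we have $\|U\|_\by^2\le2\Xi$. By antisymmetry, $\delta_1-p*\delta_1*p$ is a combination of values of $U$ of total mass at most $2$. Lemma~\ref{lem:linear} applies to $p*\delta_1*p$, with $k\ge\kappa$. Therefore
\begin{equation}\label{eq:split}
\eps_m^2\prec\eta+\frac1{\kappa N\ell^2}+\frac\sigma\ell+\Xi .
\end{equation}

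We estimate $\Xi$ by subtracting from \eqref{eq:eom} its average in $t$. This replaces $r$ by $\tilde r=r-p*r$, where $|\tilde r|\le2$. The only contractions are with marked chords, and each is bounded by a term
\[
\frac2{N\Psi}\Bigl|\Bigl\langle\delta_2(x)\delta_2(y_j)\bG_1(x')\prod_{i\ne j}\bM(y_i)\Bigr\rangle\Bigr|\le\frac2{N\sqrt\eta}\|\delta_1(x)\|_\by\|\bG_1(x')\|_\by .
\]
Here we used Cauchy-Schwarz, and the fact that $\delta_1\delta_2$ and $\eta$ are both summands of $\bM$. Hence
\begin{equation}\label{eq:contr}
\text{the contractions contribute }\prec N^{-1/2}\eps_m(1+\eps_m)\text{ to }\Xi .
\end{equation}

\subsection{Short scales}

\begin{lemma}\label{lem:UV}
For $m\le\Lambda$, we have $\eps_m\prec1$.
\end{lemma}

\begin{proof}
Let $1/N\le\ell\le1/4$, $m\le\Lambda^3$ and $\Sigma_0=0$. Then $\tilde r(t,\cdot)$ is supported on an arc $I$ of length $2\ell$. The deterministic terms in $U$ contribute $\lesssim\eps_m$ to $\Xi$. It remains to integrate $|\av{\delta_2(x)\bS(y)\bG_1(y')}_\by|$ over $y=(v,z)\in I\times\T$, where $y'=(z,u)$.

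The cubic part of $\bS$ gives at most
\[
\Bigl(\int s\|\delta_1(x)\bG_1(y)\bG_3(y)\|_\by^2\Bigr)^{1/2}\Bigl(\int\|\bG_3(y)\bG_1(y')\|_\by^2\Bigr)^{1/2}.
\]
The first factor is $\prec\eps_m\ell^{1/2}$, by \eqref{eq:append} and by \eqref{eq:strip2} for the list $(\by,x)$. In the second,
\[
\|\bG_3(y)\bG_1(y')\|_\by\le\bigl(|g(y)|+\rho_\by(y)^{1/2}\bigr)(1+\eps_{m+1}),
\]
so that factor is $\prec1+\eps_{m+1}$ by Lemma~\ref{lem:strip}. The part $k\bG_2$ gives at most
\[
\Bigl(\int k\|\delta_1(x)\bG_1(y)\|_\by^2\Bigr)^{1/2}\Bigl(\int k\Bigr)^{1/2}(1+\eps_m)\prec\ell\,\eps_m(1+\eps_m),
\]
and the part $\Sigma$ obeys the same final bound. With \eqref{eq:contr}, we find $\Xi\prec\eps_m(1+\ell^{1/2}\eps_{m+1})$. By \eqref{eq:split},
\begin{equation}\label{eq:UV}
\eps_m\le\Lambda^C\bigl(\ell^{-1}+\ell^{1/2}\eps_{m+1}\bigr).
\end{equation}

First take $\ell=1/N$. We have $\Lambda^CN^{-1/2}(9/\eta)^{1/2}=3\Lambda^C\sqrt\theta\le1/2$. Iterating \eqref{eq:UV} up to $\Lambda^3$ and using \eqref{eq:crude} gives, for $m\le\Lambda^2$,
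\[
\eps_m\le2\Lambda^CN+3\cdot2^{\Lambda^2-\Lambda^3}N^{\Lambda^2}\le N^2 .
\]
Now take $\ell=\Lambda^{-2C}/4$, so that $\eps_m\le4\Lambda^{3C}+\eps_{m+1}/2$. Iterating up to $\Lambda^2$ proves the lemma.
\end{proof}

\subsection{Long scales}

\begin{lemma}\label{lem:IR}
For $m\le\Lambda-4$, we have $\eps_m^2\le\frac12\eps_{m+4}^2+\theta^{-5}\sigma^2+\theta^{-3}\sigma\kappa$.
\end{lemma}

\begin{proof}
Write $\eps=\eps_{m+4}\prec1$, and choose
\[
\ell=\frac{\theta^2}{(\eps+\sqrt\kappa)^2},\qquad\Sigma_0=sg^3+kg+\Sigma .
\]
Let $k_1=k-bg^2=\kappa+b\av{\delta_1\delta_2}$. Then $0\le k_1\le\kappa+\eps^2$ and $\int_0^\beta k_1\prec1$, so $\|k_1\|_2\prec\eps+\sqrt\kappa$. We have $\bS-\Sigma_0=\bS'+\bS''$, where
\begin{align*}
\bS'&=g^2\bigl((s+b)\delta_2+s\delta_3+s\delta_4\bigr),\\
\bS''&=k_1\delta_2+sg(\delta_2\delta_3+\delta_2\delta_4+\delta_3\delta_4)+s\,\delta_2\delta_3\delta_4 .
\end{align*}
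Thus $\bR=\bS'*g+\bR'$, with $\bR'=\bS'*\delta_1+\bS''*\bG_1$. Taking $M=1$ in \eqref{eq:eom} gives $g=r+r*\av{\bR'}$. So, up to contractions, $U$ may be replaced in $\Xi$ by
\begin{equation}\label{eq:U}
\tilde r*\bS'*g+\tilde r*\bigl(\bR'-\av{\bR'}\bigr).
\end{equation}

\emph{The remainder.} Write $y=(v,z)$ and $y'=(z,u)$, and apply \eqref{eq:product} to each term of $\bR'$. For example,
\begin{align*}
|\av{\delta_2(x)\,\delta_2\delta_3\delta_4(y)\,\delta_1(y')}_\by|&\le\eps^3\rho_\by(y),\\
|\av{\delta_2(x)\,\delta_2\delta_3\delta_4(y)}_\by\,g(y')|&\le\eps^3\rho_\by(y)^{1/2}|g(y')| .
\end{align*}
The other terms are bounded by $\eps^3$ times one of $g(y)^2$, $|g(y)g(y')|$, $|g(y)|\rho_\by(y)^{1/2}$ and $k_1(y)$, or by $\eps^2k_1(y)|g(y')|$. Integration in $z$ gives
\begin{equation}\label{eq:rem}
|\av{\delta_2(x)\bR'(v,u)}_\by|\prec\eps^2(\eps+\sqrt\kappa)+\eps^3\int_\T\rho_\by(v,z)\,dz .
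\end{equation}
Repeat the computation without $\delta_2(x)$ and for the empty list, for which $\rho$ is invariant under rotations. This gives
\begin{equation}\label{eq:mean}
\|\av{\bR'}\|_\infty\prec\eps(\eps+\sqrt\kappa).
\end{equation}

\emph{The kernel $\tilde r$.} We claim that $\|\tilde r\|_1\le8\ell^{1/2}\|\tilde r\|_2$. For $\ell>\beta/4$, this is Cauchy-Schwarz. Otherwise, recall that $r$ is odd, symmetric about $\beta/2$, and positive and nonincreasing on $(0,\beta/2]$. Hence $\|r-r(\cdot-h)\|_1\le4\int_0^\ell r$ for $|h|\le\ell$, and so $\|\tilde r\|_1\le4\int_0^\ell r$. On the other hand,
\[
\int_0^\ell p*r=\frac1{2\ell}\int_0^{2\ell}r(v)(\ell-|\ell-v|)\,dv\le\frac1\ell\int_0^\ell v\,r(v)\,dv\le\frac12\int_0^\ell r .
\]
Thus $\int_0^\ell r\le2\int_0^\ell\tilde r\le2\ell^{1/2}\|\tilde r\|_2$, which proves the claim.

Now pair the identity $\tilde r=g-p*g-\tilde r*\av{\bR'}$ with $\tilde r$:
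\[
\|\tilde r\|_2^2\le2\|g\|_2\|\tilde r\|_2+64\,\ell\,\|\av{\bR'}\|_\infty\|\tilde r\|_2^2 .
\]
By \eqref{eq:mean}, $\ell\|\av{\bR'}\|_\infty\prec\theta^2$, so the last term can be absorbed. Therefore
\[
\|\tilde r\|_2\prec1,\qquad\|\tilde r\|_1\prec\ell^{1/2}.
\]
Partition $\T$ into arcs of length comparable to $1/(\kappa N)$. The total variation of $\tilde r$ over a period is $\lesssim1$, so \eqref{eq:strip1} gives
\[
\iint|\tilde r(t,v)|\,\rho_\by(v,z)\,dv\,dz\prec\ell^{1/2}+\frac1{\kappa N}.
\]
With \eqref{eq:rem} and \eqref{eq:mean}, the second term of \eqref{eq:U} thus contributes $\prec\theta\eps^2$ to $\Xi$.

\emph{The linear term.} The first term of \eqref{eq:U} is a sum of three variables $\delta_c(\zeta)$, with
\[
|\zeta(v,z)|\le2s\,|\tilde r(t,v)|\,g(v,z)^2\,|g(z,u)| .
\]
We have $\|\zeta/g\|_2\le2s\|\tilde r\|_2\|g\|_2\prec s$, so $[\zeta]\prec\sigma$. Since $k\ge bg^2$, also $\nu^2\prec s^2/(Nb)\lesssim\sigma^2$. Apply Lemma~\ref{lem:linear} to the list $\by$ when $c=3$, and to the list $(\by,x)$, through \eqref{eq:append}, when $c=2,4$. The linear term contributes $\prec\sigma\eps$ to $\Xi$. By \eqref{eq:contr}, so do the contractions.

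Altogether, $\Xi\prec\theta\eps^2+\sigma^2/\theta$. By the choice of $\ell$,
\[
\frac1{\kappa N\ell^2}\lesssim\frac{\eps^4+\kappa^2}{\kappa N\theta^4}\prec\theta\eps^2+\theta^{-4}\sigma^2,\qquad\frac\sigma\ell\lesssim\theta\eps^2+\theta^{-2}\sigma\kappa .
\]
Then \eqref{eq:split} gives $\eps_m^2\prec\theta\eps^2+\theta^{-4}\sigma^2+\theta^{-2}\sigma\kappa$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:fluct}]
Iterating Lemma~\ref{lem:IR} and using Lemma~\ref{lem:UV}, we get $\eps_3^2\lesssim\theta^{-5}\sigma^2+\theta^{-3}\sigma\kappa$. Expand $C_4=\av{\prod_c(g+\delta_c)}$. The linear terms vanish, and \eqref{eq:product} gives $C_4-g^4\lesssim\eps_3^2(g^2+\rho_\varnothing)$. By Lemma~\ref{lem:strip},
\[
\int_0^\beta(C_4-g^4)\le\theta^{-6}\sigma^2+\theta^{-4}\sigma\kappa\le L\sigma^2+\kappa .\qedhere
\]
\end{proof}

\section{The free energy down to zero temperature}\label{sec:proof}

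We now remove the hypothesis \eqref{eq:hyp}. The bound that it yields at strength $\kappa$ is strong enough to supply the hypothesis at strength $\kappa/4$.

\begin{prop}\label{prop:induction}
There is an absolute constant $C_*$ such that, for $\beta\ge1$ and $L/N\le\kappa\le1/\beta$,
\begin{equation}\label{eq:ind}
P(\beta,\kappa)\le Nf(\beta)+C_*\kappa N\beta\log N .
\end{equation}
\end{prop}

\begin{proof}
We first show that \eqref{eq:hyp} implies \eqref{eq:ind}. Let $s_1=1-L/N$. Props.~\ref{prop:deriv} and~\ref{prop:fluct} give
\[
\log F_{s_1}(0,\kappa)\le Y(s_1,\kappa)\le Y(0,\kappa)+\beta L\log N+\kappa N\beta .
\]
The function $\lambda\mapsto\log F_{\lambda^2}(0,\kappa)$ is nonnegative. It is also convex, being the logarithm of an averaged partition function whose Hamiltonian is affine in $\lambda$. By Lemma~\ref{lem:conc},
\[
\log F_1(0,\kappa)-\log F_{s_1}(0,\kappa)\le(1-\sqrt{s_1})\log F_4(0,\kappa)\lesssim\beta L .
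\]
Since $L\le\kappa N$, Prop.~\ref{prop:melonic} now gives \eqref{eq:ind}, with an absolute constant $C_*$.

We verify \eqref{eq:hyp} by descending induction on $\kappa$. Assume the proposition at strength $4\kappa$, which is an empty assumption when $4\kappa>1$. There are three cases.
\begin{itemize}
\item If $\kappa\beta\le1/4$, use \eqref{eq:ind} at $(\beta,4\kappa)$ and $4C_*\log N\le\Lambda$.
\item If $\kappa\beta>1/4$ and $\beta\le4$, use $P(\beta,4\kappa)\lesssim N$ and $f\ge0$.
\item If $\kappa\beta>1/4$ and $\beta>4$, use \eqref{eq:ind} at $(\beta/4,4\kappa)$. With \eqref{eq:conc} and Prop.~\ref{prop:melonic},
\[
P(\beta,4\kappa)\le4P(\beta/4,4\kappa)+CN\le Nf(\beta)+4C_*\kappa N\beta\log N+CN .
\]
\end{itemize}
In each case, \eqref{eq:hyp} holds for large $N$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
The lower bound was proved in Section~\ref{sec:var}. For $1\le\beta\le N/L$, take $\kappa=L/N$ in \eqref{eq:ind}. Since $P$ increases with $\kappa$, \eqref{eq:conc} gives
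\begin{equation}\label{eq:final}
|\E\cF_0(\beta)-Nf(\beta)/\beta|\lesssim L\log N .
\end{equation}
Letting $N\to\infty$ at fixed $\beta$ shows that $f$ is convex on $[1,\infty)$, and that $Nf(\beta)/\beta$ satisfies \eqref{eq:mono}. Hence $e_0$ exists and $0\le f(\beta)-\beta e_0\le2\log2$.

By \eqref{eq:mono}, both terms in \eqref{eq:final} vary by $O(L)$ over $[N/L,\infty]$. So \eqref{eq:final} holds for all $1\le\beta\le\infty$, and \eqref{eq:annealed} follows from \eqref{eq:conc}.

By Lemma~\ref{lem:conc}, the event $|\cF_0(\beta)-\E\cF_0(\beta)|>\log N$ has probability at most $2e^{-N(\log N)^2/C}$. Take a union bound over $1/\beta\in\{0,1/N,\dots,1\}$, and use \eqref{eq:mono} between these values. This proves \eqref{eq:quenched}.
\end{proof}

\section{The spectrum near the ground state}\label{sec:entropy}

\subsection{Positivity of the residual entropy}

The function $f(\beta)-\beta e_0$ is convex and bounded on $[1,\infty)$. It therefore decreases to a limit $S_0$, and $S(\beta):=f(\beta)-\beta f'(\beta)$ tends to $S_0$ along the points of differentiability. At such a point, let $\Sigma=G^3$ and
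\[
q_n=\frac{\hat G_n}{\hat G_{n+1}},\qquad\bar q_n=\frac{2n+3}{2n+1},\qquad\Phi_n(q)=\bigl(2n+\tfrac32\bigr)q-\bigl(2n+\tfrac52\bigr)q^{-1}-4(n+1)\log q .
\]

\begin{lemma}\label{lem:entropy}
We have
\begin{equation}\label{eq:entropy}
S(\beta)=2\log2+\sum_{n\ge0}\bigl[\Phi_n(q_n)-\Phi_n(\bar q_n)\bigr]\ \ge\ 8-2\log50 .
\end{equation}
\end{lemma}

\begin{proof}
Rescaling the circle to unit length turns the penalty in $Y(0,0)$ into $3N\beta^{-2/3}\int|\varphi|^{4/3}$. Differentiating at the maximizer gives $\beta f'=2\int_\X G^4$. Put $x_n=\hat G_n\hat\Sigma_n$, which is $O(n^{-2})$. By \eqref{eq:SD}, \eqref{eq:f} and Parseval's identity,
\[
S=2\log2-4\sum_n\log(1-x_n)-5\sum_nx_n .
\]
Since $1-x_n=\omega_n\hat G_n/2$, summation by parts gives $\sum\log(1-x_n)=\sum(n+1)\log(q_n/\bar q_n)$.

In sine coefficients, the identity $\int_0^\beta(\sin(2\pi t/\beta)\,G^4)'\,dt=0$ reads
\[
\tfrac12x_0+\sum_n\Bigl[\bigl(2n+\tfrac32\bigr)\hat\Sigma_{n+1}\hat G_n-\bigl(2n+\tfrac52\bigr)\hat\Sigma_n\hat G_{n+1}\Bigr]=0 .
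\]
By \eqref{eq:SD}, $\hat\Sigma_{n+1}\hat G_n=q_n-\bar q_n(1-x_n)$ and $\hat\Sigma_n\hat G_{n+1}=q_n^{-1}-\bar q_n^{-1}(1-x_{n+1})$. After substitution, every $x_n$ has coefficient $5$. Thus
\[
-5\sum_nx_n=\sum_n\Bigl[\bigl(2n+\tfrac32\bigr)(q_n-\bar q_n)-\bigl(2n+\tfrac52\bigr)(q_n^{-1}-\bar q_n^{-1})\Bigr],
\]
which proves the equality in \eqref{eq:entropy}.

By \eqref{eq:sine}, $1/\bar q_n\le q_n\le\bar q_n$. The formula $\Phi_n(e^y)=4(n+1)(\sinh y-y)-\cosh y$ shows that the minimum on this interval is at $1/\bar q_n$. Hence $\Phi_n(q_n)-\Phi_n(\bar q_n)\ge-2d_n$, where
\[
d_n=4+\frac4{(2n+1)(2n+3)}-4(n+1)\log\bar q_n .
\]
Stirling's formula gives $\sum_nd_n=2\log2$, and $d_0=\frac{16}3-4\log3$.

For $n=0$ we can do better, because $q_0\ge1$. Indeed,
\[
\hat G_1-\hat G_0=4\int_0^{\beta/2}G(t)\cos\frac{2\pi t}\beta\sin\frac{\pi t}\beta\,dt .
\]
The integrand changes sign once, at $\beta/4$, and $G^2$ is nonincreasing. So $\hat\Sigma_1-\hat\Sigma_0\ge G(\beta/4)^2(\hat G_1-\hat G_0)$. If $\hat G_1>\hat G_0$, then $\hat\Sigma_1>\hat\Sigma_0$, which contradicts \eqref{eq:SD}.

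On $[1,\infty)$, the minimum of $\Phi_0$ is at $5/3$, and $\Phi_0(5/3)-\Phi_0(3)=4\log\frac95-\frac83$. Therefore
\[
S\ge2\log2+4\log\tfrac95-\tfrac83-2(2\log2-d_0)=8-2\log50 .\qedhere
\]
\end{proof}

\subsection{Counting eigenvalues}

\begin{proof}[Proof of Thm.~\ref{thm:count}]
Lemma~\ref{lem:entropy} gives the bound on $S_0$. Let $R=(\log N)^A$, and let $\mathcal N$ be the number of eigenvalues in $[E_0,E_0+W]$. On the event \eqref{eq:quenched}, for all $\beta\ge1$,
\[
\log\Tr e^{-\beta(H-E_0)}=N\bigl(f(\beta)-\beta e_0\bigr)+O(\beta R).
\]
On the other hand,
\[
\mathcal Ne^{-\beta W}\le\Tr e^{-\beta(H-E_0)}\le\mathcal N+4^Ne^{-\beta W}.
\]
In the left inequality, let $N\to\infty$ and then $\beta\to\infty$. This gives $\log\mathcal N\le(S_0+o(1))N$. In the right inequality, take $\beta=N/\sqrt{WR}$. Then $\beta R=o(N)$ and $\beta W/N\to\infty$, so $\log\mathcal N\ge(S_0-o(1))N$.
\end{proof}

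\section*{Concluding remarks}

The enumeration in \cite{FLT} treats the corrections to the melonic graphs one order at a time. Thm.~\ref{thm:main} bounds their total effect on the free energy, together with any effect invisible in perturbation theory. The first correction is expected to shift the ground state energy by a constant \cite{MS}, so the error should be optimal apart from the logarithms.

Three questions are not settled here. First, we do not compute $S_0$ in closed form. The conformal solution corresponds to $q_n=(4n+5)/(4n+3)$, which minimizes $\Phi_n$ on $[1,\infty)$. Inserting it in \eqref{eq:entropy} gives numerically the predicted value $0.9297\ldots$, four times the entropy per fermion of \cite{MS}, but we have not proved that $q_n$ converges to it.

Second, the proof needs the colors for the positivity in \eqref{eq:positive}, and it needs $q=4$ so that $\int_0^\beta G^2$ grows only logarithmically. It does not cover the uncolored model or larger $q$.

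Third, the Schwarzian theory \cite{MS,SW} predicts the shape of the spectrum at distance $1/N$ from $E_0$. This lies inside our window and would require estimates of $\log Z$ with error $o(1)$.

\end{document}
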